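\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Crel}{C_{\mathrm{rel}}}
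\newcommand{\Cauth}{C_{\mathrm{auth}}}
\newcommand{\Cmis}{C_{\mathrm{mis}}}

\title{Capacity Is Uncomputable for Cost-Constrained\\ Omniscient Adversaries and for Mismatched Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study deterministic codes against an adversary who knows the transmitted codeword and is subject to one additive cost constraint. A byzantine user of a multiple access channel is an example. We consider both reliable communication and authenticated communication, and show that neither capacity is computable. For no constant $\Delta$ is there an algorithm that takes a finite memoryless channel with rational transition probabilities and returns the capacity to within $\Delta$ bits.

The same construction shows that the mismatch capacity of a discrete memoryless channel is uncomputable, even if the channel is noiseless and the decoding metric is integer valued. Hence none of these three capacities has a single-letter or finite-letter formula.

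In our channels, every nearly optimal code essentially repeats its data on several tracks, each permuted in time and with some signs flipped. The permutations must approximately satisfy a system of quadratic equations of our choice. By a theorem of Bowen, Chapman and Vidick, it is undecidable whether this can be done.
\end{abstract}

\section{Introduction}

Consider a sender who shares its channel with an adversary, such as a compromised second user of a multiple access channel (MAC). Sangwan, Bakshi, Dey and Prabhakaran~\cite{SBDP19} studied two guarantees in this setting. In \emph{reliable communication}, the receiver must decode the honest message whatever the adversary does. In \emph{authenticated communication}, it must decode when there is no attack; under attack it may abort, but it may not be fooled. They obtained single-letter capacity results for both. In each of these, the honest user holds some randomness that the adversary does not see: a key shared with the receiver, private coins, or a uniformly distributed message.

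This paper concerns the case where nothing is hidden. The code is deterministic and the error probability is maximized over messages, so the adversary in effect knows the codeword. We call it \emph{omniscient}. It is limited only by the channel law and by a cost constraint, such as a power budget. The honest user then faces an arbitrarily varying channel (AVC) with a state constraint~\cite{BBT60,CN88a} under the maximal error criterion. This is the general form of the worst-case model of coding theory.

The maximal error capacity of AVCs has been sought since the work of Kiefer and Wolfowitz~\cite{KW62}. It has been determined for several classes of channels~\cite{AW70,CK81a}. For constrained AVCs, there are also results on when positive rates are possible~\cite{WBBJ19} and on list decoding~\cite{SG12}; see~\cite{DJLSZ24} for a survey. The problem contains Shannon's zero-error capacity~\cite{Ahlswede70} and, with a cost constraint, the best rate of binary codes of a given relative distance. These reductions explain why it is difficult, but they leave open the possibility of a formula.

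The situation for authentication is similar. Without a cost constraint, the capacity against an oblivious adversary is known~\cite{KK18}, and so is the condition for positive capacity against an omniscient one~\cite{BGKKY20}. Bakshi, Prabhakaran, Dey and Kosut~\cite{BPDK26} recently listed the value of the omniscient capacity as an open problem.

We show that, with a cost constraint, there is no formula for either guarantee. Neither capacity can be approximated by any algorithm, to within any additive constant.

The proof also applies to a classical problem with no adversary in it. The \emph{mismatch capacity} is the largest rate achievable over a discrete memoryless channel when the receiver must maximize a given additive metric. It has been studied since the early 1980s~\cite{CK81b,Hui83,MKLS94,CN95}. Single-letter lower bounds, product-space improvements of them~\cite{CN95,Lapidoth96}, and single-letter upper bounds~\cite{AG21,SB22} are known. Finding a computable expression is the central open problem of that subject~\cite{SGSM20}. We show that none exists.

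There are several other related works. Uncomputability has been proved for channels with memory~\cite{EP18} and for network coding~\cite{Li23}. For AVCs whose transition probabilities are given as computable real numbers, symmetrizability is undecidable~\cite{BSP20}; this reflects the impossibility of testing such numbers for equality. Our channels are memoryless, have one sender and one receiver, and are given exactly by rational numbers. Our source of undecidability is the theorem of Bowen, Chapman and Vidick~\cite{BCV25}. It strengthens $\mathrm{MIP}^*=\mathrm{RE}$~\cite{JNVWY20} and was proved in order to refute the Aldous--Lyons conjecture~\cite{BCLV24}. Undecidability for entanglement-assisted zero-error communication is studied in~\cite{BMZ26}. In contrast, our problems are entirely classical, and the blocklength plays the role of the Hilbert space dimension.

The paper establishes:
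\begin{enumerate}
\item uncomputability of the maximal error capacity of cost-constrained AVCs, and hence of two-user byzantine MACs with a cost constraint (Theorem~\ref{thm:rel});
\item uncomputability of the authenticated communication capacity in the same setting (Theorem~\ref{thm:auth});
\item uncomputability of the mismatch capacity (Theorem~\ref{thm:mis});
\item the non-existence of finite-letter formulas for all three (Corollary~\ref{cor:formula}).
\end{enumerate}

\section{Problem Setup and Main Results}

All alphabets are finite and all transition probabilities are rational, so an instance of each problem below is a finite string. Rates are in bits. We write $[n]=\{1,\dots,n\}$ and $[0:k]=\{0,\dots,k\}$. In each problem, the capacity is the supremum of the rates $R$ for which there are codes of blocklength $n$ with $\lfloor 2^{nR}\rfloor$ messages whose error probability tends to zero as $n\to\infty$.

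\begin{defn}[Inapproximable capacity]
A capacity is \emph{inapproximable} if, for every constant $\Delta>0$, there is no algorithm that halts on every instance and outputs a rational number within $\Delta$ of the capacity of that instance.
\end{defn}

\subsection{Reliable communication}

\subsubsection{System model}
A \emph{constrained AVC} consists of a memoryless channel $W_{Y|X,S}$, a cost function $\ell$ from the state set $\cS$ to the nonnegative integers, a state $s_0$ with $\ell(s_0)=0$, and a positive integer budget $\Lambda$. A state sequence $s^n$ is \emph{admissible} if $\sum_j\ell(s_j)\le n\Lambda$.

A code consists of a message set $\cM$, an encoder $f:\cM\to\cX^n$ and a decoder $\phi:\cY^n\to\cM$. Its error probability is
\[
P_{e,\mathrm{rel}}=\max_{w\in\cM}\ \max_{s^n\text{ admissible}}\ \Prob\big(\phi(Y^n)\ne w\,\big|\,X^n=f(w),\,S^n=s^n\big).
\]
We denote the capacity by $\Crel$.

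\subsubsection{Main result}
\begin{thm}\label{thm:rel}
$\Crel$ is inapproximable.
\end{thm}

\begin{remark}
Regard $S$ as the input of the second user of a MAC, and suppose that the cost constraint binds this user whether or not it is honest. As in~\cite{SBDP19}, the largest rate at which the first user can communicate reliably is then the capacity of the AVC. So the capacity region of the two-user byzantine MAC, with deterministic codes and maximal error, is uncomputable as well.
\end{remark}

\subsection{Authenticated communication}

\subsubsection{System model}
The channel is again a constrained AVC, and $s_0$ is now the no-attack state~\cite{KK18,SBDP19}. The decoder may also output an abort symbol $\bot$. The error probability $P_{e,\mathrm{auth}}$ is the larger of
\[
\max_{w}\ \Prob\big(\phi(Y^n)\ne w\,\big|\,f(w),s_0^n\big)
\qquad\text{and}\qquad
\max_{w}\ \max_{s^n\text{ admissible}}\ \Prob\big(\phi(Y^n)\notin\{w,\bot\}\,\big|\,f(w),s^n\big).
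\]
We denote the capacity by $\Cauth$.

\subsubsection{Main result}
\begin{thm}\label{thm:auth}
$\Cauth$ is inapproximable, even for AVCs in which the output is a function of the input and the state, and equals the input under no attack.
\end{thm}

\subsection{Mismatched decoding}

\subsubsection{System model}
An instance is a discrete memoryless channel $W_{Y|X}$ and a metric $q:\cX\times\cY\to\mathbb{Z}$. Only the encoder $f$ may be designed. The receiver outputs the message $w$ that maximizes $\sum_j q(f_j(w),y_j)$, and a tie counts as an error~\cite{CN95}. The error probability is averaged over messages.\footnote{By expurgation, the capacity is the same under maximal error.} We denote the capacity by $\Cmis$.

\subsubsection{Main result}
\begin{thm}\label{thm:mis}
$\Cmis$ is inapproximable, even for the noiseless channel $Y=X$.
\end{thm}

\subsection{Capacity formulas}

By a \emph{finite-letter formula} we mean an algorithm that maps each instance to an expression
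\begin{equation}\label{eq:formula}
\operatorname*{opt}_{p_1}\ \cdots\ \operatorname*{opt}_{p_r}\ \Phi(p_1,\dots,p_r)
\end{equation}
of the following kind. Each $\operatorname{opt}$ is a supremum or an infimum over the distributions $p_i$ on a finite set that satisfy given polynomial equalities and inequalities in $p_1,\dots,p_i$. The function $\Phi$ is built, using sums, rational multiples, maxima and minima, from polynomials and from entropies of distributions that depend polynomially on $p_1,\dots,p_r$. All polynomials have rational coefficients.

This covers the usual single-letter expressions with auxiliary random variables, provided that their alphabet sizes have computable bounds. It also covers their multi-letter versions, provided that the number of letters is computable from the instance.

\begin{cor}\label{cor:formula}
None of $\Crel$, $\Cauth$ and $\Cmis$ is given by a finite-letter formula, even up to a bounded additive error.
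\end{cor}

In particular, the product-space lower bounds on $\Cmis$ from~\cite{CN95} cannot approach the capacity at any computable speed.

\begin{remark}
Our results concern the class of all finite channels. They do not rule out a formula for a particular family, such as binary channels with a bounded fraction of adversarial flips. The cost constraint is used in an essential way in Theorems~\ref{thm:rel} and~\ref{thm:auth}. We do not settle computability without it, and in particular we do not settle the computability of the Shannon capacity of a graph.
\end{remark}

\section{Proof Sketches}

This section gives the construction, states four intermediate results, and derives the theorems from them. Complete proofs of the intermediate results are in the appendices.

\subsection{Equations in signed permutation matrices}

A \emph{signed permutation matrix} has one nonzero entry, equal to $\pm1$, in each row and each column. We write $\|\cdot\|_{\HS}$ for the Frobenius norm and $\|\cdot\|_1$ for the sum of the absolute values of the entries of a matrix.

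\begin{defn}[System]
A \emph{system} is an integer $k\ge1$ and a finite set $\cA$ of integer matrices with rows and columns indexed by $[0:k]$. The \emph{defect} of a tuple $O_0=I,O_1,\dots,O_k$ of $d\times d$ signed permutation matrices is
\[
\max_{A\in\cA}\ \frac1d\Big\|\sum_{a,b}A_{ab}\,O_a^{\top}O_b\Big\|_{\HS}^2 .
\]
The system is \emph{solvable} if some tuple, of some dimension $d$, has defect zero. It is \emph{robustly unsolvable} if the infimum of the defect over all tuples of all dimensions is positive.
\end{defn}

We always assume that $\cA$ includes the $k$ equations
\begin{equation}\label{eq:trivial}
O_a^\top O_a-O_0^\top O_0=0,\qquad a\in[k].
\end{equation}
Every tuple satisfies them, so including them does not change the defect. The following consequence of~\cite{BCV25} is proved in Appendix~\ref{app:systems}.

\begin{lemma}\label{lem:systems}
There is an algorithm that maps each Turing machine to a system, which is solvable if the machine halts and robustly unsolvable if it does not.
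\end{lemma}

\subsection{Encoding a system in one bilinear form}\label{sec:form}

Fix a system. An \emph{array of length $N$} is a family $x=(x_{a,e})$ of vectors in $\mathbb{R}^N$, called \emph{tracks}, indexed by $a\in[0:k]$ and $e\in\{1,2\}$. It is \emph{binary} if all its entries are $\pm1$. Its \emph{free part} is $u(x)=(x_{0,1},x_{0,2})$, and the other $2k$ tracks are called \emph{dependent}.

The idea is that a codeword carries data in its free part, and that its dependent tracks are $x_{a,e}=O_ax_{0,e}$. The equations of the system then say that certain bilinear forms vanish on all pairs of codewords. These forms are
\begin{align}
E_{a,e}(x,x')&=\ip{x_{a,e}}{x'_{a,e}}-\ip{x_{0,e}}{x'_{0,e}}, && a\in[k],\ e\in\{1,2\},\label{eq:Eae}\\
E_{A}(x,x')&=\sum_{a,b}A_{ab}\big(\ip{x_{a,1}}{x'_{b,2}}+\ip{x'_{a,1}}{x_{b,2}}\big), && A\in\cA.\label{eq:EA}
\end{align}
We identify each form with its symmetric integer matrix of coefficients, whose rows and columns are indexed by tracks. This matrix does not depend on $N$.

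One cost constraint, or one decoding metric, imposes only one inequality on a pair of codewords. We therefore pack all the forms into one, as digits in a large base. List the forms \eqref{eq:Eae} and \eqref{eq:EA} as $E_0,\dots,E_{T-1}$, and let $E_T=\sum_{a,e}E_{a,e}$. Define
\begin{equation}\label{eq:B}
K_0=\max_{l<T}\|E_l\|_1,\qquad \beta=4K_0(k+2),\qquad B=\sum_{l=0}^{T}\beta^lE_l,\qquad K=\|B\|_1 .
\end{equation}

A matrix $J$ acts on an array by acting on each track. If $J$ is skew-symmetric, then
\begin{equation}\label{eq:skew}
B(x,Jx')=-B(x',Jx),\qquad\text{and so}\qquad B(x,Jx)=0 .
\end{equation}
The next lemma is the core of the paper.

\begin{lemma}[Rigidity]\label{lem:rigid}
If the system is robustly unsolvable, there is a $\delta>0$ with the following property. Let $N\ge1$, and let $J$ be an $N\times N$ signed permutation matrix that is either the identity or skew-symmetric. Let $\cC$ be a set of binary arrays of length $N$ such that
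\begin{equation}\label{eq:hyp}
B(c,c)\le\delta N\quad\text{and}\quad B(c,Jc')\le\delta N\qquad\text{for all }c,c'\in\cC .
\end{equation}
Then the arrays in $\cC$ have at most $2^{(2-\delta)N}$ distinct free parts.
\end{lemma}

\begin{proof}[Proof sketch]
Suppose there are more free parts. By concentration of measure, a typical point of $\{\pm1\}^{2N}$ is close to one of them. We may therefore regard the dependent tracks as Boolean functions on the whole cube. Applying \eqref{eq:hyp} to a negatively correlated pair of points shows that these functions are nearly linear. A nearly linear Boolean function is close to a single coordinate or its negative. The form $B$ then becomes an integer matrix, and \eqref{eq:hyp} forces this matrix to vanish outside a few rows and columns. Reading off its digits in base $\beta$ gives a tuple of small defect. The full proof is in Appendix~\ref{app:rigid}.
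\end{proof}

\subsection{The channels}\label{sec:channels}

Let $m\ge m_0:=8(k+1)^6K^6$ be even. The basic input alphabet is
\[
\cX_m=\big\{\text{binary arrays $x$ of length $m$ with } B(x,x)\le m^{2/3}\big\}.
\]
We identify a word $c\in\cX_m^n$ with an array of length $N=nm$ by concatenation, so that $B(c,c')=\sum_jB(c_j,c'_j)$. Let $J$ be the skew-symmetric signed permutation that maps each consecutive pair of coordinates $(\xi,\xi')$ to $(-\xi',\xi)$. It acts on each letter of a word separately.

\begin{lemma}[Codes from solutions]\label{lem:complete}
Suppose the system has a solution of dimension $d$. For every $n$ there is a set $\cD_n\subseteq\cX_m^n$ of at least $2^{(2m-1)(n-d)}$ words, with distinct free parts, such that $B(c,c')=B(c,Jc')=0$ for all $c,c'\in\cD_n$.
\end{lemma}

The proof is in Appendix~\ref{app:complete}. We now define the three instances.

\paragraph{Mismatched decoding.} The channel is noiseless on $\cX_m$, and the metric is
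\begin{equation}\label{eq:metric}
q(x,y)=B(x,Jy)-\mathbf 1\{u(x)\ne u(y)\}.
\end{equation}

\medskip
For the two AVCs, we attach a \emph{tag} to each letter. Tags allow two codewords to differ at almost all positions, so that the adversary has to pay at almost all positions. Let
\[
\Lambda=Km+1,\qquad \theta=\frac1{16m\Lambda},\qquad L=2^{(2m+1)/\theta},\qquad \cZ=\cX_m\times[L].
\]
Both AVCs have input alphabet $\cZ$ and budget $\Lambda$. Below, $z=(x,t)$ and $z'=(x',t')$ denote input letters. The free part of $z$ is $u(x)$.

\paragraph{Authenticated communication.} The states are $s_0$ and the ordered pairs $(z,z')$. In state $s_0$, the output equals the input. In state $(z,z')$, the output is $z'$ if the input is $z$, and it is a special symbol $*$ otherwise. The costs are $\ell(s_0)=0$ and
\[
\ell(z,z')=\Lambda-q(x,x').
\]

\paragraph{Reliable communication.} The output is a subset of $\cZ$ that contains the input. The states are $s_0$ and the two-element sets $\{z,z'\}$.
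\begin{itemize}
\item In state $\{z,z'\}$, the output is $\{z,z'\}$ if the input belongs to this set. Otherwise it is the set containing only the input.
\item In state $s_0$, with probability $\gamma=1/\lceil\log_2|\cZ|\rceil$ the output is the set containing only the input. Otherwise it is the set of all letters with the same free part as the input.
\end{itemize}
The costs are $\ell(s_0)=0$ and
\[
\ell(\{z,z'\})=\Lambda+1-B(x,x').
\]

\medskip
Since $|B(x,x')|\le Km$ and $|B(x,Jx')|\le Km$, all costs in both AVCs lie in $[0,2\Lambda]$. All three instances can be computed from the system and $m$.

\begin{prop}\label{prop:gap}
Let $C_m$ be the capacity of any one of these three instances.
\begin{enumerate}
\item[(a)] If the system is solvable, then $C_m\ge 2m-3$ for every even $m\ge m_0$.
\item[(b)] If the system is robustly unsolvable and $\delta$ is as in Lemma~\ref{lem:rigid}, then $C_m\le(2-\delta)m+1$ for every even $m\ge\max\{m_0,\delta^{-3}\}$.
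\end{enumerate}
\end{prop}

Part (a) uses Lemma~\ref{lem:complete}. For part (b), we show that a good code satisfies \eqref{eq:hyp} and carries almost no information outside its free parts. In the first two instances, the latter follows from skew-symmetry. In the third, it follows from the noise in state $s_0$. The proof is in Appendix~\ref{app:gap}.

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{thm:rel}, \ref{thm:auth} and~\ref{thm:mis}]
Suppose an algorithm approximates one of the three capacities to within $\Delta$ on the instances above. We may take $\Delta$ to be an integer. Given a Turing machine, compute the system of Lemma~\ref{lem:systems}. Run the machine, and in parallel compute the estimates $\hat C_m$ for $m=m_0,m_0+2,\dots$, stopping if some $\hat C_m<2m-3-\Delta$.

If the machine halts, no such $m$ exists, by Proposition~\ref{prop:gap}(a). If it does not halt, every large $m$ qualifies, by Proposition~\ref{prop:gap}(b). So exactly one of the two processes stops. This decides the halting problem, a contradiction.
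\end{proof}

\begin{remark}
The argument uses only the ability to certify upper bounds. Thus it also rules out any algorithm that lists, for each instance, an infinite sequence of valid converse bounds whose infimum is within $\Delta$ of the capacity.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:formula}]
It suffices to show that \eqref{eq:formula} can be computed to any precision $\epsilon$. Replace the function $-t\log_2t$ on $[0,1]$ by a polynomial with rational coefficients, accurate enough that $\Phi$ changes by at most $\epsilon/2$ everywhere. This can be done effectively, and the nested suprema and infima also change by at most $\epsilon/2$. Comparing the new expression with a rational number is a first-order question about the ordered field of real numbers, which is decidable~\cite{Tarski51}. A search over rationals locates its value to within $\epsilon/2$.
\end{proof}

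\appendix

\section{Undecidability of systems (Proof of Lemma~\ref{lem:systems})}\label{app:systems}

A \emph{game} consists of a finite question set $\cV$, an answer length $r$, a rational distribution $\mu$ on $\cV\times\cV$, and sets $\cR_{v,v'}\subseteq\mathbb F_2^r\times\mathbb F_2^r$ of rejected answer pairs. A \emph{strategy} of dimension $d$ assigns to each $v\in\cV$ a unitary representation $U_v$ of the group $\mathbb F_2^r$ on $\mathbb C^d$. Equivalently, it assigns $r$ commuting unitary involutions to each question. The matrices
\[
P_{v,\alpha}=2^{-r}\sum_{g\in\mathbb F_2^r}(-1)^{\alpha\cdot g}\,U_v(g),\qquad \alpha\in\mathbb F_2^r,
\]
are orthogonal projections that sum to $I$. The \emph{rejection probability} of the strategy is
\begin{equation}\label{eq:reject}
\sum_{v,v'}\mu(v,v')\sum_{(\alpha,\alpha')\in\cR_{v,v'}}\frac1d\tr\big(P_{v,\alpha}P_{v',\alpha'}\big).
\end{equation}

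\begin{thm}[Bowen, Chapman and Vidick~\cite{BCV25}]\label{thm:bcv}
There is an algorithm that maps each Turing machine to a game with the following properties. If the machine halts, there is a strategy with rejection probability $0$ in which every $U_v(g)$ is a signed permutation matrix. If it does not halt, every strategy has rejection probability at least $1/2$.
\end{thm}

This is part of the main theorem of~\cite{BCV25}, known as $\mathrm{TailoredMIP}^*=\mathrm{RE}$. The games and the perfect strategies there have further structure that we do not need. We have made all answers equally long by appending bits that are ignored.

\begin{proof}[Proof of Lemma~\ref{lem:systems}]
Take the game of Theorem~\ref{thm:bcv}. The unknowns are $O_0=I$ and one matrix $O_{v,g}$ for each $v\in\cV$ and $g\in\mathbb F_2^r$. Besides \eqref{eq:trivial}, the equations are
\begin{align}
O_{v,g}^\top O_{v,h}-O_0^\top O_{v,g+h}&=0 &&\text{for all }v,g,h,\label{eq:group}\\
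\sum_{(\alpha,\alpha')\in\cR_{v,v'}}\ \sum_{g,h}(-1)^{\alpha\cdot g+\alpha'\cdot h}\,O_{v,g}^\top O_{v',h}&=0 &&\text{whenever }\mu(v,v')>0.\label{eq:win}
\end{align}

Suppose the machine halts, and put $O_{v,g}=U_v(g)$ for the perfect strategy. These matrices are orthogonal involutions, hence symmetric, so \eqref{eq:group} holds. For projections, $\tr(PP')=\|PP'\|_{\HS}^2$. So every product in \eqref{eq:reject} with $\mu(v,v')>0$ is zero, and \eqref{eq:win} holds.

Now suppose there is a sequence of tuples whose defect tends to zero. Write $X\approx X'$ if $\|X-X'\|_{\HS}^2/d\to0$ along this sequence. Fix $v$ and abbreviate $O_{v,g}$ to $V_g$. Equation \eqref{eq:group} with $g=h$ gives $V_0\approx I$. With $h=0$, it then gives $V_g^\top\approx V_g$. Hence $V_gV_h\approx V_{g+h}$ for all $g,h$.

We round this to an exact representation in the usual way. Let $\Omega$ be the set of signed standard basis vectors $\omega$ such that $V_gV_h\omega=V_{g+h}\omega$ for all $g,h$. Two different signed basis vectors are at squared distance at least $2$, so $\Omega$ contains all but a vanishing fraction of them. For $\omega\in\Omega$ and any $g,h,h'$,
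\[
V_gV_h(V_{h'}\omega)=V_gV_{h+h'}\omega=V_{g+h+h'}\omega=V_{g+h}(V_{h'}\omega).
\]
So each $V_{h'}$ permutes $\Omega$. Define $U_v(g)$ to be $V_g$ on the span of $\Omega$ and the identity on its orthogonal complement. This is a representation of $\mathbb F_2^r$, and $U_v(g)\approx O_{v,g}$.

By \eqref{eq:win}, $\sum_{(\alpha,\alpha')\in\cR_{v,v'}}P_{v,\alpha}P_{v',\alpha'}\approx0$ whenever $\mu(v,v')>0$. Since $|\tr X|/d\le\|X\|_{\HS}/\sqrt d$, the rejection probability tends to zero. By Theorem~\ref{thm:bcv}, the machine halts.
\end{proof}

\section{Rigidity (Proof of Lemma~\ref{lem:rigid})}\label{app:rigid}

We use the following theorem. For $f:\{\pm1\}^M\to\{\pm1\}$, let $\hat f(S)=\E[f(u)\prod_{i\in S}u_i]$ for $S\subseteq[M]$, where $u$ is uniform.

\begin{thm}[Friedgut, Kalai and Naor~\cite{FKN02}; see also~{\cite[Ch.~2]{ODonnell14}}]\label{thm:fkn}
There is an absolute constant $\kappa$ such that, for every $M\ge1$ and every $f:\{\pm1\}^M\to\{\pm1\}$, there are $i\in[M]$ and a sign $\varepsilon$ with
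\[
\Prob\big(f(u)\ne\varepsilon u_i\big)\le\kappa\sum_{|S|\ne1}\hat f(S)^2 .
\]
\end{thm}

Let $0<\delta\le1$. Suppose that $\cC$ satisfies \eqref{eq:hyp} and has more than $2^{(2-\delta)N}$ distinct free parts. We will construct a tuple of dimension $N$ with defect $O(\sqrt\delta)$. For a robustly unsolvable system, this is impossible once $\delta$ is small, which proves the lemma. Throughout, constants in $O(\cdot)$ depend only on the system, and we put $\eta=\sqrt\delta\,N$.

Write $Q(x)=B(x,x)$, let $\|x\|$ be the Euclidean norm of an array, and let $\dist$ be the Hamming distance. We need three properties of $B$.
\begin{enumerate}
\item[(P1)] $Q(Jx)=Q(x)$, because $J$ is orthogonal.
\item[(P2)] Changing one entry of one of two binary arrays $x,x'$ changes $B(x,x')$ by at most $2K$.
\item[(P3)] On arrays whose free part is zero, $Q(x)\ge\|x\|^2$, and hence $|B(x,x')|\le\frac12\big(Q(x)+Q(x')\big)$.
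\end{enumerate}
For (P3), note that such arrays satisfy $E_T(x,x)=\|x\|^2$ and $|E_l(x,x)|\le K_0\|x\|^2$ for $l<T$. Since $\sum_{l<T}\beta^l\le2\beta^{T-1}$, we get $Q(x)\ge\beta^{T-1}(\beta-2K_0)\|x\|^2\ge\|x\|^2$.

\paragraph{Step 1: Extending the code to the whole cube.}
For $u\in\{\pm1\}^{2N}$, let $c(u)\in\cC$ be an array whose free part is nearest to $u$, and let $D(u)$ be this distance. The function $D$ changes by at most $1$ when one coordinate changes. For uniform $u$, McDiarmid's inequality~\cite{McDiarmid89} gives
\[
2^{-\delta N}\le\Prob\big(D(u)=0\big)\le\exp\big(-(\E D)^2/N\big),
\]
so $\E D\le\eta$.

Let $F(u)$ be the binary array with free part $u$ and the dependent tracks of $c(u)$. Let $G(u)=JF(J^{-1}u)$. The free part of $G(u)$ is also $u$, and $J^{-1}u$ is uniform when $u$ is. By \eqref{eq:hyp}, (P1) and (P2),
\begin{equation}\label{eq:diag}
\E\,Q(F(u))=\E\,Q(G(u))\le O(\eta).
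\end{equation}
In the same way, for \emph{every} joint distribution of $(u,u')$ with uniform marginals,
\begin{equation}\label{eq:cross}
\E\,B\big(F(u),G(u')\big)\le O(\eta).
\end{equation}

\paragraph{Step 2: The extension is nearly linear.}
This step adapts the dictatorship test with negative correlation used for Max-Cut in~\cite{KKMO07}. Expand $F(u)=\sum_S\hat F(S)\prod_{i\in S}u_i$, and similarly $G$. The coefficients are real arrays. Since $F$ and $G$ both have free part $u$, the arrays $\hat F(S)$ and $\hat G(S)$ have free part zero when $|S|\ne1$. The difference $\hat F(S)-\hat G(S)$ has free part zero for every $S$. By (P3), every term is nonnegative in the sums
\[
\nu=\sum_{|S|\ne1}\big[Q(\hat F(S))+Q(\hat G(S))\big],\qquad \nu'=\sum_{|S|=1}Q\big(\hat F(S)-\hat G(S)\big).
\]

We bound $B(\hat F(S),\hat G(S))$ in three cases.
\begin{itemize}
\item $S=\emptyset$. We have $\hat G(\emptyset)=J\hat F(\emptyset)$. So $B(\hat F(\emptyset),\hat G(\emptyset))\ge0$, by (P3) if $J=I$ and by \eqref{eq:skew} otherwise.
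\item $|S|=1$. Parseval's identity gives $\sum_SQ(\hat F(S))=\E\,Q(F(u))$, and similarly for $G$. By polarization and \eqref{eq:diag},
\[
\sum_{|S|=1}B\big(\hat F(S),\hat G(S)\big)=\frac12\sum_{|S|=1}\big[Q(\hat F(S))+Q(\hat G(S))\big]-\frac{\nu'}2\le-\frac{\nu+\nu'}2+O(\eta).
\]
\item $|S|\ge2$. By (P3), $\sum_{|S|\ge2}|B(\hat F(S),\hat G(S))|\le\nu/2$.
\end{itemize}
Now let the pairs $(u_i,u'_i)$ be independent, with uniform marginals and $\E\,u_iu'_i=-1/2$. Then
\[
\E\,B\big(F(u),G(u')\big)=\sum_S\Big(-\frac12\Big)^{|S|}B\big(\hat F(S),\hat G(S)\big)\ge\frac{\nu+\nu'}4-\frac\nu8-O(\eta).
\]
Comparing with \eqref{eq:cross} gives $\nu+\nu'=O(\eta)$. By (P3) and Parseval's identity,
\begin{equation}\label{eq:linear}
\sum_{|S|\ne1}\|\hat F(S)\|^2=O(\eta),\qquad \E\,\|F(u)-G(u)\|^2=O(\eta).
\end{equation}

\paragraph{Step 3: Passing to an integer matrix.}
Apply Theorem~\ref{thm:fkn} to each entry of each dependent track of $F$, and sum the bounds using \eqref{eq:linear}. This gives a linear map $\Sigma$ with three properties. The array $\Sigma u$ has free part $u$. Each entry of $\Sigma u$ is a fixed coordinate of $u$ times a fixed sign. Finally, $\E\dist(F(u),\Sigma u)=O(\eta)$. By \eqref{eq:linear}, $\E\dist(G(u),\Sigma u)=O(\eta)$ too.

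Write $\Sigma u=\sum_iu_i\sigma_i$, where $i$ runs over the $2N$ coordinates of $u$. The arrays $\sigma_i$ have entries in $\{0,\pm1\}$ and disjoint supports. Define the integer matrix
\[
\Gamma_{ii'}=B(\sigma_i,\sigma_{i'}).
\]
For any permutation $\pi$ of the coordinates and any signs $\varepsilon_i$, the vector with entries $u'_i=\varepsilon_iu_{\pi(i)}$ is uniform. So \eqref{eq:cross} and (P2) give
\[
\sum_i\varepsilon_i\,\Gamma_{\pi(i),i}=\E\,B(\Sigma u,\Sigma u')\le O(\eta),
\]
uniformly in $\pi$ and the signs. Hence $\sum_i|\Gamma_{\pi(i),i}|=O(\eta)$ for every $\pi$.

Choose a maximal collection of nonzero entries of $\Gamma$, no two in the same row or column. Their positions extend to a permutation, and each has absolute value at least $1$. So the collection has $O(\eta)$ members. Call a coordinate \emph{bad} if it is the row or column index of one of them, and \emph{good} otherwise. There are $O(\eta)$ bad coordinates, and by maximality
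\begin{equation}\label{eq:Gammazero}
\sum_{l=0}^T\beta^lE_l(\sigma_i,\sigma_{i'})=\Gamma_{ii'}=0\qquad\text{for all good }i,i'.
\end{equation}

\paragraph{Step 4: Reading off the digits.}
The array $\sigma_i$ has exactly one nonzero entry in its free part. Let $n_i$ be the number of its nonzero entries in dependent tracks. Then
\[
E_T(\sigma_i,\sigma_i)=n_i-k,\qquad |E_l(\sigma_i,\sigma_{i'})|\le K_0(n_i+1)\quad\text{for all $i'$ and all }l<T .
\]
If $n_i>k$, then $n_i+1\le(k+2)(n_i-k)$, and therefore
\[
\Gamma_{ii}\ge\beta^T(n_i-k)-2\beta^{T-1}K_0(n_i+1)\ge\beta^{T-1}(n_i-k)\big(\beta-2K_0(k+2)\big)>0 .
\]
So every good $i$ has $n_i\le k$. For good $i,i'$ and $l<T$, the integer $E_l(\sigma_i,\sigma_{i'})$ then has absolute value at most $K_0(k+1)<\beta$. Reducing \eqref{eq:Gammazero} modulo $\beta,\beta^2,\dots,\beta^T$ in turn gives
\begin{equation}\label{eq:digits}
E_l(\sigma_i,\sigma_{i'})=0\qquad\text{for all good $i,i'$ and all }l<T.
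\end{equation}

\paragraph{Step 5: Constructing the tuple.}
Write a coordinate of $u$ as $(e,j)$, with $e\in\{1,2\}$ and $j\in[N]$. Let $(e,j)$ be good, and let $a\in[k]$. Apply \eqref{eq:digits} to the forms \eqref{eq:Eae} with $i=i'=(e,j)$. It says that $\sigma_{(e,j)}$ has exactly one nonzero entry in track $(a,e)$ and none in track $(a,3-e)$.

Because the supports are disjoint, different values of $j$ give different positions for this entry. So there is an $N\times N$ signed permutation matrix $O_{a,e}$ whose $j$th column is track $(a,e)$ of $\sigma_{(e,j)}$ whenever $(e,j)$ is good. The same holds for $a=0$ with $O_{0,e}=I$.

For $A\in\cA$, let $X_A=\sum_{a,b}A_{ab}O_{a,1}^\top O_{b,2}$. If $(1,j)$ and $(2,j')$ are good, then \eqref{eq:EA} and \eqref{eq:digits} give
\[
(X_A)_{jj'}=E_A\big(\sigma_{(1,j)},\sigma_{(2,j')}\big)=0 .
\]
Thus $X_A$ is supported on $O(\eta)$ rows and columns. In each row and each column, the absolute values of its entries sum to at most $\|A\|_1$. Hence $\|X_A\|_{\HS}^2=O(\eta)$.

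Applied to the equations \eqref{eq:trivial}, this gives $\|O_{a,2}-O_{a,1}\|_{\HS}^2=\|O_{a,1}^\top O_{a,2}-I\|_{\HS}^2=O(\eta)$. We may therefore replace $O_{b,2}$ by $O_{b,1}$ in each $X_A$ and keep the bound $O(\eta)$. The tuple $(O_{a,1})_{a\in[0:k]}$ has defect $O(\eta/N)=O(\sqrt\delta)$, as claimed. \qed

\section{Codes from solutions (Proof of Lemma~\ref{lem:complete})}\label{app:complete}

Let $O_0,\dots,O_k$ be a solution of dimension $d$. For $u_1,u_2\in(\{\pm1\}^m)^d$, let $c$ be the binary array of length $dm$ with tracks
\begin{equation}\label{eq:intended}
c_{a,e}=(O_a\otimes I_m)\,u_e .
\end{equation}
Here $O_a\otimes I_m$ permutes the $d$ blocks of length $m$ and flips some of their signs. Let $c'$ be obtained in the same way from $u'_1,u'_2$.

The forms \eqref{eq:Eae} vanish on $(c,c')$ because each $O_a$ is orthogonal. The forms \eqref{eq:EA} vanish because $\sum_{a,b}A_{ab}O_a^\top O_b=0$. So $B(c,c')=0$. The matrix $J$ acts identically within each block and so commutes with $O_a\otimes I_m$. Hence $Jc'$ also has the form \eqref{eq:intended}, and $B(c,Jc')=0$.

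It remains to ensure that the $d$ letters of $c$ lie in $\cX_m$. The matrix $B$ has trace zero, and its off-diagonal entries only connect tracks with $e=1$ to tracks with $e=2$. So a binary array $x$ of length $m$ lies in $\cX_m$ if
\begin{equation}\label{eq:nearorth}
|\ip{x_{a,1}}{x_{b,2}}|\le m^{2/3}/K\qquad\text{for all }a,b\in[0:k].
\end{equation}

Fix any $u_1$. Each block of $u_2$ appears in at most $k+1$ letters of $c$, and so it meets at most $(k+1)^2$ blocks of $u_1$ in the conditions \eqref{eq:nearorth}. By Chebyshev's inequality, a uniformly random block violates one of these conditions with probability at most $(k+1)^2K^2m^{-1/3}$. This is at most $1/2$, as $m\ge m_0$. The blocks of $u_2$ can be chosen separately, so at least $2^{(2m-1)d}$ pairs $(u_1,u_2)$ give a word in $\cX_m^d$.

Let $x^\circ$ be the letter whose tracks $(a,1)$ all equal one binary vector, and whose tracks $(a,2)$ all equal a binary vector orthogonal to it. Then $B(x^\circ,x^\circ)=B(x^\circ,Jx^\circ)=0$. Take $\cD_n$ to consist of all concatenations of $\lfloor n/d\rfloor$ of the words above, padded to length $n$ with copies of $x^\circ$. \qed

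\section{The capacity gap (Proof of Proposition~\ref{prop:gap})}\label{app:gap}

For $c,c'\in\cX_m^n$, let $d_0(c,c')$ be the number of positions $j$ with $u(c_j)\ne u(c'_j)$. By \eqref{eq:metric},
\begin{equation}\label{eq:qsum}
q(c,c'):=\sum_jq(c_j,c'_j)=B(c,Jc')-d_0(c,c'),\qquad\text{and}\qquad q(c,c)=0 .
\end{equation}
When we apply $B$, $q$ or $d_0$ to letters or words over $\cZ$, the tags are ignored.

\subsection{Achievability for a solvable system}

\paragraph{Mismatched decoding.}
Use the code $\cD_n$ of Lemma~\ref{lem:complete}. If $c'$ is sent, it has metric $0$, and every other codeword $c$ has metric $-d_0(c,c')<0$. So there are no errors, and $\Cmis\ge2m-1$.

\paragraph{A code for the two AVCs.}
Choose words from $\cD_n$ greedily, keeping $d_0\ge n/(2m)$ between any two. The free parts in $\cD_n$ are distinct, so each chosen word excludes at most $2^n\cdot2^{2m\cdot n/(2m)}=2^{2n}$ words. We obtain at least $2^{(2m-1)(n-d)-2n}$ words, and at most $2^{2mn}$.

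Next, choose a tag word in $[L]^n$ for each of them, so that any two tag words agree in at most $\theta n$ positions. Each tag word excludes at most $2^nL^{n-\theta n}=2^{-2mn}L^n$ candidates, so a greedy choice succeeds.

The result is a code $\cC\subseteq\cZ^n$ of rate at least $2m-3-o(1)$. Any two distinct codewords $c,c'$ satisfy
\begin{equation}\label{eq:code}
B(c,c')=B(c,Jc')=0,\qquad d_0(c,c')\ge\frac n{2m},\qquad |\{j:c_j=c'_j\}|\le\theta n .
\end{equation}

\paragraph{Authenticated communication.}
The decoder accepts the received word if it is a codeword, and aborts otherwise. Under no attack it is always correct. To turn $c$ into another codeword $c'$, the adversary must use the state $(c_j,c'_j)$ wherever $c_j\ne c'_j$. All costs lie in $[0,2\Lambda]$, so by \eqref{eq:qsum} and \eqref{eq:code} the total cost is at least
\[
\sum_{j=1}^n\big(\Lambda-q(c_j,c'_j)\big)-2\Lambda\theta n=n\Lambda+d_0(c,c')-\frac n{8m}>n\Lambda .
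\]
No admissible attack succeeds, so $\Cauth\ge2m-3$.

\paragraph{Reliable communication.}
The output is a sequence of sets $Y_1,\dots,Y_n$. The decoder looks for a unique codeword in $Y_1\times\dots\times Y_n$. The transmitted codeword always lies in this product.

Fix the transmitted codeword $c$ and an admissible $s^n$. Call a codeword $c'\ne c$ a \emph{rival} if it lies in the product with positive probability. For a rival $c'$, let
\[
\Pi(c')=\big\{j:\ c_j\ne c'_j\text{ and }s_j=\{c_j,c'_j\}\big\}.
\]
At any position outside $\Pi(c')$ where $c_j\ne c'_j$, the state must be $s_0$ and the free parts must agree.

We first show that there are fewer than $4m$ rivals. Each $\Pi(c')$ contains all positions where the free parts of $c$ and $c'$ differ, so it has size at least $n/(2m)$. Two rivals $c',c''$ agree at every position of $\Pi(c')\cap\Pi(c'')$, so this intersection has size at most $\theta n\le n/(16m^2)$. If there were $4m$ rivals, the union of their sets would have size at least
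\[
4m\cdot\frac n{2m}-\binom{4m}{2}\frac n{16m^2}>n,
\]
which is impossible.

We next show that each rival is eliminated with high probability. Admissibility and $B(c,c')=0$ give
\[
n\Lambda\ge\sum_{j\in\Pi(c')}\big(\Lambda+1-B(c_j,c'_j)\big)\ge n(\Lambda+1)-2\Lambda\big(n-|\Pi(c')|\big).
\]
So at least $n/(2\Lambda)$ positions lie outside $\Pi(c')$. The two codewords agree in at most $\theta n\le n/(4\Lambda)$ positions. Hence there are at least $n/(4\Lambda)$ positions where they differ and the state is $s_0$. At each of these, independently, $c'$ is eliminated with probability $\gamma$.

The error probability is therefore at most $4m(1-\gamma)^{n/(4\Lambda)}$, uniformly in $c$ and $s^n$. This tends to zero, so $\Crel\ge2m-3$.

\subsection{Converse for a robustly unsolvable system}

Let $m\ge\delta^{-3}$ and $N=nm$. Then
\begin{equation}\label{eq:small}
n\le\delta N,\qquad\text{and}\qquad B(c,c)\le m^{2/3}n\le\delta N\quad\text{for all }c\in\cX_m^n .
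\end{equation}

We begin with a bound that serves for two of the problems. Suppose a family of words $(c^w)$ in $\cX_m^n$ satisfies
\begin{equation}\label{eq:pairwise}
q(c^w,c^{w'})<0\qquad\text{for all }w\ne w'.
\end{equation}
Add the inequalities for $(w,w')$ and $(w',w)$. By \eqref{eq:skew} and \eqref{eq:qsum}, this gives $d_0(c^w,c^{w'})>0$, so the free parts are distinct. Also, $B(c^w,Jc^{w'})<d_0(c^w,c^{w'})\le n$ for $w\ne w'$, and $B(c^w,Jc^w)=0$. By \eqref{eq:small}, Lemma~\ref{lem:rigid} applies. The family therefore has at most $2^{(2-\delta)N}$ members.

\paragraph{Mismatched decoding.}
The channel is noiseless, so each message is decoded correctly either always or never. If the error probability is at most $1/2$, at least half of the messages are decoded correctly. Their codewords satisfy \eqref{eq:pairwise}. Hence $\Cmis\le(2-\delta)m$.

\paragraph{Authenticated communication.}
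The channel is deterministic, so a code with error probability below $1$ makes no errors. In particular, the received word $f(w')$ is decoded to $w'$. For $w\ne w'$, the states $(f_j(w),f_j(w'))$ turn $f(w)$ into $f(w')$, so they cannot be admissible. Their total cost is $n\Lambda-q(f(w),f(w'))$. Thus the codewords, with their tags removed, satisfy \eqref{eq:pairwise}. Hence $\Cauth\le(2-\delta)m$.

\paragraph{Reliable communication.}
Consider a code with $P_{e,\mathrm{rel}}=\epsilon<1/2$, and let $c,c'$ be the codewords of two different messages. Take $s_j=\{c_j,c'_j\}$ where they differ, and $s_j=s_0$ where they agree. Under this state sequence, $c$ and $c'$ produce the same output distribution, so the sequence cannot be admissible. Its cost is at most $n(\Lambda+1)-B(c,c')$. Therefore $B(c,c')<n$. By \eqref{eq:small} and Lemma~\ref{lem:rigid} with $J=I$, the codewords have at most $2^{(2-\delta)N}$ distinct free parts.

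Now send a uniformly distributed message $W$ under the admissible sequence $s_0^n$. The output is determined by the free part of the codeword, the random set of positions at which the input is revealed, and the inputs at those positions. The random set is independent of $W$ and has expected size $\gamma n$. So
\[
I(W;Y^n)\le(2-\delta)N+\gamma n\log_2|\cZ|\le(2-\delta)nm+n .
\]
By Fano's inequality, $(1-\epsilon)\log_2|\cM|\le1+(2-\delta)nm+n$. Hence $\Crel\le(2-\delta)m+1$. \qed

\end{document}
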